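\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\sK}{\mathsf K}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\bH}{\mathbf H}

\begin{document}

\title{An optimal refinement of the restriction estimate in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $3<p\le4$ we bound the $L^p(\R^3)$ norm of the extension operator of the paraboloid by the $L^2$ masses of the data on caps, with the optimal power of the cap size. We also prove the sharp $L^p\to L^p$ restriction estimate for $s$-dimensional measures, $5/3\le s\le2$. The proof uses a Kakeya type theorem of OpenAI, refined decoupling, and a three-ends incidence estimate.
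\end{abstract}

\maketitle

\section{Introduction}

For a function $f$ on the unit disc $B^2(0,1)$, the extension operator of the paraboloid is
\[
Ef(x,t)=\int e^{i(x\cdot\xi+t|\xi|^2)}f(\xi)\,d\xi,\qquad (x,t)\in\R^2\times\R .
\]
Stein conjectured that
\begin{equation}\label{stein}
\|Ef\|_{L^p(\R^3)}\le C_p\|f\|_p
\end{equation}
for all $p>3$. The Stein--Tomas theorem gives $p\ge4$, and Bourgain \cite{B} was the first to go below $4$. Tao's bilinear theorem \cite{T03} gave $p>10/3$. Polynomial partitioning led to $p>13/4$ in Guth's paper \cite{G} and to $p>3+3/13$ in Wang's \cite{W}. Wang and Wu obtained $p>3+3/14$ in \cite{WW22} and $p>22/7$ in \cite{WW24}. After Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$, two preprints of OpenAI \cite{O1,O2} established \eqref{stein} for all $p>3$.

The exponent in \eqref{stein} cannot be lowered any further. We show that the right-hand side can be made much smaller, throughout the range. Let $\tau$ run over the dyadic squares of side $d(\tau)\le1$, and put $f_\tau=f\mathbf 1_\tau$.

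\begin{theorem}\label{main}
Let $3<p\le4$ and $\e>0$. Then
\begin{equation}\label{main-est}
\|Ef\|_{L^p(\R^3)}^p\le C_{p,\e}\sum_\tau d(\tau)^{p-4-\e}\|f_\tau\|_2^p .
\end{equation}
For $3<p<10/3$ this inequality is false with $\e=0$.
\end{theorem}

By H\"older's inequality, the sum in \eqref{main-est} is $O(\|f\|_p^p)$ when $\e<2p-6$. So Theorem \ref{main} contains \eqref{stein} for all $p>3$. It is strictly stronger. If $\int_\tau|f|^2\le d(\tau)^{\beta}$ for all $\tau$, where $\frac{8-2p}{p-2}<\beta<2$, then the sum is $O(1)$ for small $\e$, although every norm $\|f\|_q$ with $q>2$ can be arbitrarily large.

Estimates of this type go back to Bourgain and to Moyua, Vargas and Vega \cite{MVV} at $p=4$. For $p>10/3$, \eqref{main-est} follows from \cite{T03} and the Whitney decomposition of \cite{TVV}. The new range is $3<p\le10/3$. There we also obtain
\begin{equation}\label{product}
\|Ef\|_p\le C_{p,a}\|f\|_2^{2/p}\sup_\tau\big(d(\tau)^{a}\|f_\tau\|_{L^2_{ave}}\big)^{1-2/p},\qquad 0\le a<\frac{2(p-3)}{p-2},
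\end{equation}
where $\|f_\tau\|_{L^2_{ave}}=\|f_\tau\|_2/d(\tau)$. The main estimate of \cite{WW22} is a local form of the case $a=0$.

Our second result extends \eqref{stein} to fractal measures. The case $s=2$ is the local form of Stein's conjecture.

\begin{theorem}\label{fractal}
Let $5/3\le s\le2$ and $p\ge\frac{6s}{3s-2}$. Let $\mu$ be a positive measure on $B^2(0,1)$ with $\mu(B(\xi,r))\le r^s$ for all $\xi$ and $r$. Then for all $\e>0$ and $R\ge1$,
\begin{equation}\label{fractal-est}
\|E(g\,d\mu)\|_{L^p(B_R)}\le C_\e R^{\frac{2-s}p+\e}\|g\|_{L^p(\mu)} .
\end{equation}
Neither the exponent $\frac{6s}{3s-2}$ nor the power $\frac{2-s}p$ can be lowered.
\end{theorem}

See \cite{OPP} for the analogous problem on the parabola. We expect Theorem \ref{fractal} to hold for $s\ge4/3$, but our argument stops at $5/3$.

The same proof gives the exponential sum case of the small cap conjecture of Demeter, Guth and Wang \cite{DGW} in $\R^3$ for $\alpha\ge3/4$. See \cite{GMO} for earlier work.

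\begin{corollary}\label{smallcap}
Let $3/4\le\alpha\le1$, let $\Xi\subset B^2(0,1)$ be $R^{-\alpha}$-separated, and let $|a_\xi|\le1$. Then
\[
\frac1{R^3}\int_{B_R}\Big|\sum_{\xi\in\Xi}a_\xi e^{i(x\cdot\xi+t|\xi|^2)}\Big|^{2+\frac1\alpha}\le C_\e R^{1+\e}\,\#\Xi .
\]
\end{corollary}

All three results come from an inverse theorem, Theorem \ref{inverse}. It says that for $p\le10/3$, if $\|Ef\|_p$ is large, then at some scale the wave packets of $f$ have large density in a single box. (For wave packet densities see also \cite{GW,O1}.)

To prove it, we follow the wave packets responsible for a level set of $Ef$ from scale $R$ down to scale $1$. Suppose that between two scales a fraction $m$ of their energy survives. For \eqref{stein} it is enough that the density grows by at most $m^{-2}$, and a solution focusing at one point shows that this bound is sharp. We prove that the growth is at most $m^{-3/2}$ as soon as the wave packets contribute at many different times.

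Two methods are used. Where the set of these times is regular, we combine a Kakeya type theorem from \cite{O1} with refined decoupling, in $\R^3$ for round boxes and in $\R^2$ for thin boxes. Where the set has a long gap, we use three ends of each tube. Two ends do not suffice, because a thin box may turn from one end to the next.

The theorem from \cite{O1} is an essential input, and it comes from a recent preprint. We state it as Theorem \ref{openai} and use nothing else from \cite{O1,O2} as a black box. The idea of measuring density by ellipses with a small penalty for eccentricity is also from \cite{O1}. The selection of chains and the degree bounds in Section \ref{sec-chains} follow Temur \cite[Section 4]{Te}. Two-ends arguments are due to Wolff \cite{Wo}, and their combination with refined decoupling to Wang and Wu \cite{WW22,WW24}.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{sec-prelim} states the inverse theorem and our two main tools. Section \ref{sec-chains} builds the chains of wave packets. Section \ref{sec-scales} reduces the inverse theorem to two propositions, which are proved in Sections \ref{sec-first} and \ref{sec-second}. Section \ref{sec-final} deduces the results above.

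\medskip
\noindent{\bf Notations.}

\noindent$\bullet$ Along a sequence $R\to\infty$, $A\lessapprox B$ means $A\le R^{o(1)}B$. We pass to subsequences freely. An event is \emph{large} if its probability is $\gtrapprox1$.

\noindent$\bullet$ We cut off Schwartz tails at $\rho=R^{\eta}$ times their natural scale, where $\eta\to0$ sufficiently slowly. The resulting errors are $O(R^{-A})$ for every $A$. We call them negligible and omit them.

\noindent$\bullet$ $F$ denotes an ellipse in $\R^2$ centered at $0$, with semiaxes $w\le L$. Its polar is $F^\circ$. For a fixed small $\ka>0$ we put $W(F)=Lw(L/w)^\ka$.

\section{Preliminary tools and lemmas}\label{sec-prelim}

\subsection{Wave packets and their density}
Let $f\in L^2$ be supported in $B^2(0,2)$. Fix a real $\chi\in C_c^\infty((-1,1)^2)$ with $\sum_{\nu\in\Z^2}\chi(\xi-\nu)^2=1$. Scales $r\ge1$ are powers of $4$.

An \emph{$r$-packet} is a triple $b=(I_b,\nu_b,z_b)$, where $I_b=[t_b,t_b+r)$ is a dyadic interval, $\nu_b\in r^{-1/2}\Z^2$, $|\nu_b|\le4$, and $z_b\in r^{1/2}\Z^2$. Its velocity is $U_b=-2\nu_b$ and its axis is $\ell_b(t)=z_b+(t-t_b)U_b$. Put
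\[
\chi_b(\xi)=\chi(r^{1/2}(\xi-\nu_b)),\qquad c_b=E(f\chi_b)(z_b,t_b).
\]
For each dyadic interval $I$ of length $r$, Fourier series give
\begin{equation}\label{frame}
f=\frac r{4\pi^2}\sum_{I_b=I}c_b\chi_be^{-i(z_b\cdot\xi+t_b|\xi|^2)},\qquad
r\sum_{z_b}|c_b|^2=4\pi^2\|f\chi_b\|_2^2 .
\end{equation}
A \emph{box} is a set of $r$-packets of the form
\[
B=\{b: I_b=I,\ U_b\in u+F,\ z_b\in y+rF\},\qquad r^{-1/2}\le w\le L\le1 .
\]
The density of $f$ at scale $r$ is
\[
D_r(f)=\sup_B\frac1{rLw}\sum_{b\in B}|c_b|^2 .
\]
In particular $|c_b|^2\le D_r(f)$.

\begin{theorem}\label{inverse}
For $2<p\le10/3$, $\e>0$ and $R\ge1$,
\[
\|Ef\|_{L^p(B_R)}^p\le C_{p,\e}R^\e\|f\|_2^2\sup_{1\le r\le R}r\,D_r(f)^{\frac{p-2}2}.
\]
\end{theorem}

\subsection{Refined decoupling}
Let $d\in\{1,2\}$ and let $M$ be comparable to a fixed positive power of $R$. On $\R^d\times[-2M,2M]$ consider a finite sum
\begin{equation}\label{sum}
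u(X,T)=\sum_{v\in\mathbb V}M^{d/2}\int e^{i((X-Z_v)\cdot\zeta+T|\zeta|^2)}\varphi_v(M^{1/2}(\zeta-\zeta_v))\,d\zeta .
\end{equation}
Here the $\varphi_v$ lie in a bounded subset of $C_c^\infty$, $|\zeta_v|\lesssim1$, and each unit cube contains $O(1)$ of the points $(M^{1/2}\zeta_v,M^{-1/2}Z_v)$. Let $k(X,T)$ be the number of $v$ with $|X-Z_v+2T\zeta_v|\le\rho M^{1/2}/2$.

The refined decoupling theorem \cite[Theorem 4.2]{GIOW}, found independently by Du and Zhang, gives
\[
\int_{\{k\sim k_0\}}|u|^{2+4/d}\lessapprox k_0^{2/d}M^{1+d/2}\#\mathbb V .
\]
Summing over dyadic $k_0$, we get for every $h>0$
\begin{equation}\label{dec}
\int_{\{|u|^2>hk\}}|u|^2\lessapprox h^{-2/d}M^{1+d/2}\#\mathbb V .
\end{equation}

\subsection{A Kakeya type estimate for regular sets of times}
The following is \cite[Theorem 2.2]{O1}, in the counting form of \cite[Lemma 3]{Te}. We have taken $\zeta=\ka/2$ and $\e_0\le\ka/2$ there.

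\begin{theorem}\label{openai}
Given $0<\ka<1/10$ and $0<\sigma\le1$, there is $0<\e_0\le\ka/2$ with the following property. Let $\La\to\infty$ be dyadic. Let $\Gamma$ be a finite set of pairs $(v,t)$ with $t\in\La^{-1}\Z\cap[0,1)$. Let each $v$ determine $U_v,V_v\in\R^2$, and let $|U_v|$, $|V_v|$ and $\delta^{-1}$ be bounded by a fixed power of $\La$. Assume:
\begin{enumerate}
\item For each $v$ and $1\le2^k\le\La$, the set $\{t:(v,t)\in\Gamma\}$ meets at most $\La^{\e_0}2^{\sigma k}$ dyadic intervals of length $2^{-k}$. Each of these intervals contains at most a fraction $\La^{\e_0}2^{-\sigma k}$ of the set.
\item $\#\{v:U_v\in u+F,\ V_v\in y+F\}\le d\,W(F)$ for all $u,y$ and all $F$ with $w\ge\delta$.
\end{enumerate}
Then there is $\Gamma'\subset\Gamma$ with $\#\Gamma'\ge\La^{-o(1)}\#\Gamma$ such that
\[
\#\{v:(v,t)\in\Gamma',\ U_v\in u+F,\ V_v+tU_v\in y+\La^{-1}F\}\le\La^{-1-\sigma+11\ka+o(1)}d\,W(F)
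\]
for all $t,u,y$ and all $F$ with $\La\delta\le w\le L\le1$. The terms $o(1)$ are uniform in $\Gamma$.
\end{theorem}

\section{Reduction to chains of wave packets}\label{sec-chains}

Suppose that Theorem \ref{inverse} fails for some $p$ and some $\e<1$. Put $\gamma=2/(p-2)\ge3/2$ and $\ka=\e/20$. By \eqref{frame} with $r=1$,
\[
|Ef(x,t)|\lesssim_A\sum_{b:\,t\in I_b}|c_b|(1+|x-z_b|)^{-A},
\]
so the theorem holds for bounded $R$. Hence there is a sequence of pairs $(f,R)$ with $R\to\infty$ and
\begin{equation}\label{normal}
D_r(f)\le r^{-\gamma}\quad(1\le r\le R),\qquad \|Ef\|^p_{L^p(B_R)}\ge R^\e\|f\|_2^2>0 .
\end{equation}
This forces $\|f\|_2\ge R^{-C}$. By pigeonholing, there is a set $Q_0$ of $n_0$ $1$-packets in $B_{2R}$ with $|c_b|\sim a_0\ge R^{-C}$ and
\begin{equation}\label{fail}
a_0^pn_0\gtrapprox R^\e\|f\|_2^2 .
\end{equation}

Fix an even integer $N$. Let $M$ be the largest power of $4$ with $M^N\le R$, and put $r_j=M^j$. The terms $o(1)$ may depend on $N$.

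\subsection{Selecting the chains}
An $r_j$-packet $v$ is a \emph{parent} of an $r_{j-1}$-packet $b$ if
\[
I_b\subset I_v,\qquad|\nu_v-\nu_b|\le4r_{j-1}^{-1/2},\qquad|z_b-\ell_v(t_b)|\le\rho r_j^{1/2}.
\]
Inserting \eqref{frame} in the definition of $c_b$ gives $c_b=\sum_{I_v\supset I_b}c_vA(b,v)$, where
\[
A(b,v)=\frac{r_j}{4\pi^2}\int\chi_b\chi_ve^{i((z_b-z_v)\cdot\xi+(t_b-t_v)|\xi|^2)}d\xi=O(1).
\]
By integration by parts, the total contribution of the non-parents is negligible. A \emph{chain} is a sequence $(b_0,\dots,b_N)$ in which each $b_j$ is a parent of $b_{j-1}$. We write $I_j=I_{b_j}$. In a chain, for $i\le j$,
\begin{equation}\label{drift}
|U_{b_j}-U_{b_i}|\lesssim r_i^{-1/2},\qquad|\ell_{b_j}(t_{b_i})-z_{b_i}|\lessapprox r_j^{1/2}.
\end{equation}

\begin{lemma}\label{select}
There are sets $Q_j$ of $n_j$ $r_j$-packets with $|c_b|\sim a_j$, numbers $k_j\ge1$, and a random chain with $b_j\in Q_j$, with the following properties. Let $Q_j^*$ be the set of values taken by $b_j$.
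\begin{enumerate}
\item Each $b\in Q^*_{j-1}$ has $\sim k_j$ parents in $Q_j$, and $|\sum_{v\in Q_j}c_vA(b,v)|\gtrapprox a_{j-1}$.
\item For $i\le j$, each value of $(b_i,\dots,b_j)$ has probability $\lessapprox(n_ik_{i+1}\cdots k_j)^{-1}$.
\item Each value of $b_j$ has probability $\approx1/n_j$. For $i\le j$ there is $P(i,j)\ge1$ such that each value of $(b_j,I_i)$ has probability $\approx(n_jP(i,j))^{-1}$.
\item There is $d_j$ such that a box with ellipse $F$ contains $\lessapprox d_jW(F)$ packets of $Q_j^*$. This also holds when $L>1$.
\item There are $w_j\le L_j$ such that $Q_j^*$ is partitioned into \emph{groups}, each contained in a box with semiaxes $w_j,L_j$. Each group has $\approx d_jW_j$ packets, where $W_j=L_jw_j(L_j/w_j)^\ka$.
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (1) and (2) survive conditioning on a large event. Suppose $b_0,\dots,b_{j-1}$ have been constructed. A packet has $\lessapprox M$ parents. So we can pigeonhole $a_j\gtrapprox a_{j-1}/M$ such that the set $Q$ of all parents with $|c_v|\sim a_j$ satisfies the lower bound in (1) on a large event. Condition on this event, and on the number of parents of $b_{j-1}$ in $Q$ being $\sim k$.

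Let $b_j$ be a uniformly chosen parent of $b_{j-1}$ in $Q$. Put $\Theta=e^{\sqrt{\log R}}$. Call $v\in Q$ heavy if $\Pb(b_j=v)>\Theta/\#Q$, and light otherwise. One of these two classes carries half of the sum in (1) with probability at least $1/2$. Replace $Q$ by this class, condition on that event, and pigeonhole the new number $k'$ of parents.

If the class is light and $k'\ge k/\Theta$, we stop and choose $b_j$ anew in the same way. Then $\Pb(b_j=v)\lessapprox1/\#Q$. Otherwise $k\,\#Q$ has dropped by a factor $\gtrsim\Theta$, and we repeat. There are $O(\sqrt{\log R})$ rounds, and each costs a factor $O(\log R)$. This proves (1) and (2).

Now fix $j$, and discard the packets of probability less than $1/(2n_j)$. Repeatedly choose a box with dyadic semiaxes for which the probability of its remaining packets, divided by $W(F)$, is largest. Remove these packets as a group. Pigeonhole the semiaxes, and the dyadic size $d_j/n_j$ of this ratio. We retain $\lesssim n_j/(d_jW_j)$ groups. All of them were present when the first was removed, so in any box their union has probability $\lesssim d_jW(F)/n_j$. Do this for every $j$.

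Finally, let $X_1,\dots,X_A$ list the variables $b_j$, $(b_j,I_i)$, and the group of $b_j$. There is an event of probability $\lambda\gtrapprox1$ on which the value of each $X_a$ has probability $\sim p_a$. From this event, repeatedly delete any fiber $\{X_a=x\}$ whose remaining probability is less than $c\lambda p_a/A$. For small $c$, at least half of the event survives. Conditioned on it, each $X_a$ is uniform up to $R^{o(1)}$. This gives (3)--(5).

If $L>1$, then since velocities are bounded, the box is covered by $O(|F|/|F'|)$ boxes whose ellipse $F'$ has semiaxes $\min(w,1)$ and $1$. This gives the last claim in (4).
\end{proof}

Define the energy, the surviving fraction and the density by
\[
\cE_j=r_j^2a_j^2n_j,\qquad m_j=\cE_{j-1}/\cE_j,\qquad K_j=d_ja_j^2/r_j .
\]
Using (4) on a single packet, (5) on a group, and \eqref{frame}, we get
\begin{equation}\label{ends}
a_j^2\lessapprox K_j\lessapprox D_{r_j}(f)\le r_j^{-\gamma},\qquad \cE_N\lessapprox R\|f\|_2^2 .
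\end{equation}

\subsection{One step}
Fix a dyadic interval $J=[t_J,t_J+r_j)$ and a frequency $\nu$ at scale $r_{j-1}$. To each $r_{j-1}$-packet $b$ with $I_b\subset J$ and $\nu_b=\nu$ we attach the point
\begin{equation}\label{coords}
X_b=r_{j-1}^{-1/2}\ell_b(t_J),\qquad T_b=(t_b-t_J)/r_{j-1}.
\end{equation}
These points are $1$-separated. After the substitution $\xi=\nu+r_{j-1}^{-1/2}\zeta$, the sum in (1) has modulus $a_j|u(X_b,T_b)|$, with $u$ of the form \eqref{sum} and $d=2$. Each $v\in Q_j$ appears for $O(1)$ pairs $(J,\nu)$. Since $u$ has bounded Fourier support,
\begin{equation}\label{local}
a_{j-1}^2/a_j^2\lessapprox\int_{B((X_b,T_b),\rho)}|u|^2\qquad(b\in Q^*_{j-1}).
\end{equation}

\begin{lemma}\label{step}
Put $\Delta_j=Mk_ja_j^2/a_{j-1}^2$.
\begin{enumerate}
\item[(a)] Each $v\in Q_j$ is a parent of $\lessapprox\Delta_j$ packets of $Q^*_{j-1}$ with any given time interval.
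\item[(b)] $k_j\gtrapprox m_ja_{j-1}^2/a_j^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) These packets have $O(1)$ frequencies, and their positions lie in $O(\rho^2)$ squares of side $r_j^{1/2}$. Fix a frequency, a square, and one such packet $b^*$ in it. Throughout the square, only the $\sim k_j$ parents of $b^*$ contribute to the sum in (1). Their sum in \eqref{frame} has squared $L^2$ norm $O(r_jk_ja_j^2)$. By Parseval at scale $r_{j-1}$, the squares of the sums in (1) add up to $O(Mk_ja_j^2)$. Each of them is $\gtrapprox a_{j-1}^2$.

(b) Let $h=a_{j-1}^2/(k_ja_j^2)$. On the ball in \eqref{local} we have $k(X,T)\lesssim k_j$. So \eqref{local} remains true if we integrate only over $\{|u|^2>R^{-o(1)}hk\}$. Summing over $b$ and using \eqref{dec} gives $n_{j-1}a_{j-1}^2/a_j^2\lessapprox h^{-1}M^2n_j$. This says $m_jh\lessapprox1$.
\end{proof}

\subsection{Counting chains}
Given $i<j$, we will always write
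\[
\La=r_j/r_i,\qquad m=\cE_i/\cE_j,\qquad G=\La^{-2}(K_i/K_j)\,d_jW_i .
\]
Products over $l$ run over $i<l\le j$. Note that $G\prod\Delta_l=d_iW_i\prod k_l$.

\begin{lemma}\label{count}
Let $\Omega$ be a large event. There is a group $B\subset Q_i^*$ such that $\gtrapprox G\prod\Delta_l$ sequences $(b_i,\dots,b_j)$ with $b_i\in B$ occur in $\Omega$. These sequences have $\gtrapprox G$ distinct endpoints $b_j$.
\end{lemma}

\begin{proof}
Some group satisfies $\Pb(\Omega\cap\{b_i\in B\})\gtrapprox d_iW_i/n_i$, and (2) gives the first claim. All $b_i\in B$ have the same time interval. So by Lemma \ref{step}(a), each $b_j$ is the endpoint of $\lessapprox\prod\Delta_l$ of the sequences.
\end{proof}

\begin{lemma}\label{basic}
For $i\le l\le j$,
\[
K_i\lessapprox\La^2K_j,\qquad m\La\lessapprox P(i,j)\lessapprox\La,\qquad P(i,l)P(l,j)\lessapprox P(i,j).
\]
\end{lemma}

\begin{proof}
By \eqref{drift}, the endpoints in Lemma \ref{count} lie in $\lessapprox1$ boxes with semiaxes $w_i,L_i$. So $G\lessapprox d_jW_i$, which is the first inequality.

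Counting all sequences $(b_i,\dots,b_j)$ by means of Lemma \ref{step}(a) gives
\[
n_i\prod k_l\lessapprox n_jP(i,j)\prod\Delta_l .
\]
This says $m\La\lessapprox P(i,j)$. The bound $P(i,j)\lessapprox\La$ is trivial.

Let $\bH$ denote Shannon entropy, and ignore errors $o(\log R)$. By (1) and (2), $\bH(b_i,\dots,b_j)=\log(n_ik_{i+1}\cdots k_j)$ for all $i\le j$. Hence $b_i$ and $b_j$ have no mutual information given $b_l$. Therefore
\[
\bH(I_i|b_j)\ge\bH(I_l|b_j)+\bH(I_i|b_l,b_j)=\bH(I_l|b_j)+\bH(I_i|b_l).
\]
By (3), this is the last inequality.
\end{proof}

\section{Finding the correct scales}\label{sec-scales}

Our two methods give the following estimates.

\begin{proposition}\label{regular}
For $0<\sigma\le1$ there is $\e_1=\e_1(\sigma,\ka)>0$ with the following property. Let $i<j$ be even, let $j-i\ge1/\e_1$, and suppose that
\begin{equation}\label{reg}
\La^{-\e_1}\le P(l,j)(r_l/r_j)^\sigma\le\La^{\e_1}\qquad(i\le l\le j).
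\end{equation}
Suppose also that one of the following holds:
\begin{enumerate}
\item[(A)] $w_ir_i^{1/2}\ge\La^{1/2}$;
\item[(B)] $L_ir_i^{1/2}\le\La^\ka$;
\item[(C)] $w_ir_i^{1/2}\le\La^\ka$ and $L_i/w_i\ge\La^{4/\ka}$.
\end{enumerate}
Then $K_i\lessapprox\La^{13\ka}m^{-3/2}K_j$.
\end{proposition}

\begin{proposition}\label{three}
Let $i\le l<j$, and suppose that $P(l,j)\ge R^c$ for some fixed $c>0$. Then $K_i\lessapprox(r_j/r_l)^C\La^{3/2}K_j$, where $C$ is an absolute constant.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{inverse}]
For fixed $N$, pass to a subsequence along which the base $R$ logarithms of $K_j$, $\cE_j$, $P(i,j)$, $w_j$ and $L_j$ converge. The limits are bounded uniformly in $N$. Assign to $x\in[0,1]$ the index $2\lfloor xN/2\rfloor$, and let $N\to\infty$ along a nonprincipal ultrafilter. From $K_j$, $\cE_j$ and $P(i,j)$ we obtain functions $\sK(x)$, $\sE(x)$ and $\sP(x,y)$.

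By Lemma \ref{basic}, $\sP$ is superadditive, $0\le\sP(x,y)\le y-x$, the function $\sK(x)+2x$ is nondecreasing, and
\begin{equation}\label{energy}
\sE(y)-\sE(x)\ge y-x-\sP(x,y).
\end{equation}
By \eqref{fail} and \eqref{ends},
\begin{equation}\label{contra}
\sK(x)\le-\gamma x,\qquad \sK(0)+\gamma\sE(0)\ge\gamma(\sE(1)-1+\e).
\end{equation}

\emph{Step 1: the local dimension of the times.} Let $\mathsf S(x,y)$ be the infimum of $\sum\sP(x_a,x_{a+1})$ over all partitions of $[x,y]$. This function is additive, so $\mathsf S(x,y)=\int_x^y\sigma$ for some function $0\le\sigma\le1$. Summing \eqref{energy} over partitions shows that it holds with $\mathsf S$ in place of $\sP$.

The function $\Psi=\sP-\mathsf S$ is nonnegative and superadditive. For every $\eta>0$, some partition of $[0,1]$ has $\sum\Psi<\eta$. The same bound then holds for any disjoint family of intervals that avoids the partition points. By the Vitali covering lemma, $\Psi(x,z)=o(z-x)$ as $z\downarrow x$, for almost every $x$. Hence, for almost every $x$,
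\begin{equation}\label{diff}
\sP(y,z)=\sigma(x)(z-y)+o(z-x)\quad\text{uniformly in }y\in[x,z].
\end{equation}

Put $\Phi(x)=\sK(x)+\frac32\sE(x)+13\ka x$. Then $\Phi(x)+2x$ is nondecreasing. Let $\Sigma$ be the support of the measure $\sigma\,dx$. Let $x_1=\max\Sigma$, or $x_1=0$ if $\Sigma$ is empty. We will show that $\Phi(0)\le\Phi(x_1)$.

\emph{Step 2: points with $\sigma(x)>0$.} Suppose \eqref{diff} holds at such a point $x$, and let $i$ be its index. Let $0\le\omega_1\le\omega_2$ be the limits of $\log_R(w_ir_i^{1/2})$ and $\log_R(L_ir_i^{1/2})$. Take $z>x$ close to $x$, with index $j$.

Then \eqref{reg} holds for a set of $N$ in the ultrafilter. Indeed, the convergence is uniform in $l$, because $P(l,j)\lessapprox P(l-1,j)\lessapprox MP(l,j)$. Moreover, (A) holds if $\omega_1>0$, (B) holds if $\omega_2=0$, and (C) holds if $\omega_1=0<\omega_2$. Proposition \ref{regular} gives $\Phi(x)\le\Phi(z)$. Thus $\Phi'\ge0$ almost everywhere on $\{\sigma>0\}$.

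\emph{Step 3: the remaining points.} Call $y$ \emph{active} if $\mathsf S(y,z)>0$ for all $z>y$. Apply Proposition \ref{three} with the indices of $x\le y<z$, and let $z\downarrow y$. This gives
\begin{equation}\label{active}
\sK(x)\le\sK(y+)+\tfrac32(y-x)\qquad(x\le y,\ y\text{ active}).
\end{equation}

All but countably many points of $\Sigma$ are limits from the right of active points. So $\sK'\ge-3/2$ almost everywhere on $\Sigma$. Also $\sE'\ge1$ almost everywhere on $\{\sigma=0\}$. Together with Step 2, this shows that $\Phi'\ge0$ almost everywhere on $\Sigma$.

If $(x,y)$ is a component of $(0,x_1)\setminus\Sigma$, then $y$ is active and $\sE(y)-\sE(x)\ge y-x$. So \eqref{active} gives $\Phi(x)\le\Phi(y+)$. The closures of these components are disjoint, and the singular part of the measure $d\Phi$ is nonnegative. Hence $\Phi(0)\le\Phi(x_1)$.

\emph{Step 4: conclusion.} The function $\sE$ is nondecreasing, $\gamma\ge3/2$, and $\sE(1)-\sE(x_1)\ge1-x_1$. Therefore
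\[
\sK(0)+\gamma\sE(0)\le\sK(x_1)+\gamma\sE(x_1)+13\ka\le\gamma(\sE(1)-1)+13\ka .
\]
Since $13\ka<\e$, this contradicts \eqref{contra}.
\end{proof}

\section{First method: regular times}\label{sec-first}

We prove Proposition \ref{regular} with $\e_1=\e_0/5$, where $\e_0$ is from Theorem \ref{openai}. Write $w=w_i$ and $L=L_i$. Lemma \ref{basic} and \eqref{reg} give
\begin{equation}\label{m}
m\lessapprox1,\qquad\La^{1-\sigma}\lessapprox\La^{\ka/10}m^{-1}.
\end{equation}

Let $l=i$ or $l=(i+j)/2$. In each dyadic interval of length $r_j$, rescaled to $[0,1)$, apply Theorem \ref{openai} to the set of values of $(b_j,I_l)$. We take $V_v=z_v/r_j$, $\delta=r_j^{-1/2}$, and $r_j/r_l$ in place of $\La$. The hypotheses follow from \eqref{reg}, from $M\le\La^{\e_1}$, and from Lemma \ref{select}(3),(4).

We obtain a large event $\Omega_l$ with the following property. Let $I$ be a dyadic interval of length $r_l$ with left endpoint $t$, and let $F$ have minor semiaxis at least $r_j^{1/2}/r_l$. Among the $b_j$ that occur in $\Omega_l$ with $I_l=I$,
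\begin{equation}\label{kak}
\#\{b_j:U_{b_j}\in u+F,\ \ell_{b_j}(t)\in y+r_lF\}\lessapprox(r_j/r_l)^{-1-\sigma+11\ka}d_jW(F).
\end{equation}

\subsection{Case (A)}
Apply Lemma \ref{count} to $\Omega_i$, and let $F$ be the ellipse of the resulting group. We have $r_iw\ge r_j^{1/2}$. So by \eqref{drift}, the endpoints lie in $\lessapprox1$ of the sets in \eqref{kak}. Thus $G\lessapprox\La^{-1-\sigma+11\ka}d_jW_i$, that is, $K_i\lessapprox\La^{1-\sigma+11\ka}K_j$. Now use \eqref{m}.

\subsection{Case (B)}
A group has $O(\La^{4\ka})$ packets, and $W_i\ge1/r_i$. Hence $K_i\lessapprox\La^{4\ka}a_i^2$.

Take $l=(i+j)/2$. By Lemma \ref{select}(2), some $b_i$ starts $\gtrapprox k_{i+1}\cdots k_j$ sequences $(b_i,\dots,b_j)$ in $\Omega_l$. By \eqref{drift}, the packets $b_i$ and $b_j$ determine such a sequence up to $\lessapprox1$ choices. So Lemma \ref{step}(b) shows that there are $\gtrapprox ma_i^2/a_j^2$ distinct endpoints.

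Since $r_lr_i^{-1/2}=r_j^{1/2}$, these endpoints lie in $\lessapprox1$ of the sets in \eqref{kak}, with $F$ the disc of radius $r_i^{-1/2}$. It follows that
\[
ma_i^2\lessapprox\La^{(1-\sigma+11\ka)/2}K_j .
\]
Now use \eqref{m}.

\subsection{Case (C)}
We first bound the concentration of $Ef$ along strips of a prescribed direction. Fix $1\le l\le N$ and use the coordinates \eqref{coords} for the step from $r_l$ to $r_{l-1}$.

A \emph{block} consists of the $b\in Q^*_{l-1}$ with given $J$ and $\nu$ for which $X_b$ lies in a given lattice square of side $M$. Suppose that each block is assigned a direction. Tile the plane by $1\times M^{1/2}$ rectangles whose long side has this direction. A \emph{strip} consists of the members of the block with a given $T_b$ and with $X_b$ in a given rectangle.

\begin{lemma}\label{strips}
For $h>0$, the strips with more than $hM^{-1/2}\Delta_l$ members contain $\lessapprox h^{-2}m_l^{-1}n_{l-1}$ packets in total.
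\end{lemma}

\begin{proof}
Fix a block, and rotate so that its direction is the $X_2$-axis. Keep in $u$ only the terms with $Z_v$ within $O(M)$ of the block. Each $v\in Q_l$ is kept for $O(1)$ blocks.

Write $u=\sum_\omega u_\omega$, sorting the terms by the unit square $\omega$ that contains $(M^{1/2}\zeta_{v,2},M^{-1/2}Z_{v,2})$. By Plancherel in $X_2$,
\[
\int|u_\omega|^2dX_2\sim M^{1/2}\int|u_{\omega,\eta}(X_1,T)|^2d\eta .
\]
Here $\eta=M^{1/2}\zeta_2$ ranges over an interval of length $O(1)$, and $u_{\omega,\eta}$ is of the form \eqref{sum} with $d=1$. Let $k_\omega(X_1,T)$ be the counting function of $u_{\omega,\eta}$.

Let $S$ be one of the strips in question, with center $(X_S,T_S)$. Write $\omega\sim S$ if
\[
|X_{S,2}-Z_{v,2}+2T_S\zeta_{v,2}|\le\rho M^{1/2}/4
\]
for some term $v$ of $u_\omega$. The other $u_\omega$ are negligible near $S$. The $\zeta_2$-supports of the $u_\omega$ with $\omega\sim S$ have overlap $O(\rho)$. Let $q_S$ be the square of side $4\rho$ centered at $(X_{S,1},T_S)$. Summing \eqref{local} over $S$ gives
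\begin{equation}\label{strip}
hM^{1/2}k_l\le\#S\,\frac{a_{l-1}^2}{a_l^2}\lessapprox M^{1/2}\sum_{\omega\sim S}\int\!\!\int_{q_S}|u_{\omega,\eta}|^2\,dX_1\,dT\,d\eta .
\end{equation}

On $q_S$, every term counted by $\sum_{\omega\sim S}k_\omega$ is a parent of each member of $S$. So this sum is $O(k_l)$. Hence \eqref{strip} remains true if we integrate only over $\{|u_{\omega,\eta}|^2>R^{-o(1)}hk_\omega\}$.

Each triple $(\omega,X_1,T)$ is used by $\lessapprox1$ strips. Sum over the strips and the blocks, and apply \eqref{dec} with $d=1$. This gives
\[
\sum_S\#S\,a_{l-1}^2/a_l^2\lessapprox h^{-2}M^2n_l,
\]
which is the claim.
\end{proof}

The direction of a group is that of the major axis of its box. The direction of a chain is that of the group of $b_i$. The next lemma shows that thin groups do not turn. It is here that we use the factor $(L/w)^\ka$ in $W$.

\begin{lemma}\label{direction}
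Assume {\rm(C)}. After deleting chains of total probability $\lessapprox\La^{-1}$, the following holds for all $i<l\le j$. If the packets $b_{l-1}$ of two chains lie in the same block, then the directions of the chains are within $\La^{-1}$ of each other.
\end{lemma}

\begin{proof}
Call $b,b'\in Q_i^*$ \emph{close} if their times lie in the same dyadic interval $J$ of length $r_j$, and $|\ell_b-\ell_{b'}|\lessapprox r_jw$ on $J$. By \eqref{drift}, two chains through the same block have close packets $b_i$. We delete every $b$ that is close to a member of a group whose direction differs from that of the group of $b$ by more than $\La^{-1}$.

Fix a group $B$. Consider the groups $B'$ that have a member close to a member of $B$. They are contained in $\lessapprox\La$ boxes whose ellipse is the disc of radius $\La L$. By Lemma \ref{select}(4),(5), there are $\lessapprox\La^3L^2/W_i$ such groups.

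Fix one of them, at angle more than $\La^{-1}$ to $B$. Let $F$ and $F'$ be the ellipses of $B$ and $B'$. Suppose $b\in B$ is close to a member of $B'$. Then $(U_b,\ell_b(t_J)/r_j)$ lies in fixed translates of both $R^{o(1)}(F\times F)$ and $R^{o(1)}(F'\times F')$. So it lies in a fixed ball of radius $\lessapprox\La w$. Such $b$ lie in $\lessapprox1$ boxes whose ellipse is the disc of radius $\La^2w$, and there are $\lessapprox d_i\La^4w^2$ of them.

Hence the deleted fraction of $B$ is
\[
\lessapprox\La^7L^2w^2/W_i^2=\La^7(w/L)^{2\ka}\le\La^{-1}.\qedhere
\]
\end{proof}

Give each block the direction of some surviving chain through it, if there is one. Apply Lemma \ref{strips} for $i<l\le j$, with $h=R^{o(1)}m_l^{-1/2}$ sufficiently large. We obtain a large event $\Omega\subset\Omega_i$ of surviving chains, on which each $b_{l-1}$ lies in a strip with $\lessapprox(m_lM)^{-1/2}\Delta_l$ members.

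Let $B$ be the group that Lemma \ref{count} gives for $\Omega$. Cut $B$ into $O(\La^\ka)$ pieces. In each piece, the positions lie within $r_i^{1/2}$ of a line in the direction of $B$.

Consider the sequences in $\Omega$ that start in one piece, and fix $b_l$. Then $b_{l-1}$ has a fixed time interval and $O(1)$ possible frequencies. For each frequency, \eqref{drift} confines $X_{b_{l-1}}$ to an $R^{o(1)}\times R^{o(1)}M^{1/2}$ rectangle in the direction of $B$. By Lemma \ref{direction}, $b_{l-1}$ therefore lies in one of $\lessapprox1$ strips.

It follows that each $b_j$ is the endpoint of $\lessapprox\La^\ka(m\La)^{-1/2}\prod\Delta_l$ sequences. So there are $\gtrapprox G\La^{1/2-\ka}m^{1/2}$ distinct endpoints.

These endpoints lie in $\lessapprox1$ of the sets in \eqref{kak} for $\Omega_i$, where $F$ has semiaxes $\La^{1/2}w$ and $L$. Since $W(F)\le\La^{1/2}W_i$, we get
\[
K_i\lessapprox m^{-1/2}\La^{1-\sigma+12\ka}K_j .
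\]
By \eqref{m}, this completes the proof of Proposition \ref{regular}.\qed

\section{Second method: three ends}\label{sec-second}

We prove Proposition \ref{three}. Put $H=r_j/r_l$, and write $A\preceq B$ if $A\lessapprox H^CB$ for an absolute constant $C$. Let $w=w_i$, $L=L_i$, and
\[
\alpha=w\La^{-1/2},\qquad\beta=\max(L/\La,\alpha),\qquad d=d_j(L/w)^\ka .
\]
Note that $\alpha\ge r_j^{-1/2}$. By the definition of $G$, we have to prove
\begin{equation}\label{goal}
G\preceq dL\alpha .
\end{equation}

Divide space and time by $r_j$. In each time interval, the packets of $Q_j^*$ become lines $V+tU$, $0\le t\le1$. Let $A$ be a rectangle whose short side is at least $\alpha$ and whose ratio of sides is at most $L/w$. By Lemma \ref{select}(4),
\begin{equation}\label{KT}
\text{a translate of }A\times A\text{ contains }\lessapprox d|A|\text{ of the points }(V,U).
\end{equation}

\subsection{Bushes}
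Let $J$ be a dyadic interval whose length before rescaling is $r_l$. A \emph{bush in $J$} is a nonempty set of at least $G/H$ lines $b_j$, all joined by chains to a single group in $Q_i^*$ whose time lies in $J$. A bush inherits the time and the direction of its group.

For each $J$, choose a maximal family of disjoint bushes in $J$. With probability at least $1/2$, the line $b_j$ belongs to a chosen bush in $I_l$. Indeed, otherwise Lemma \ref{count}, applied to the complementary event, would produce a further bush.

By Lemma \ref{select}(3), there are therefore $\gtrapprox n_j$ lines that each belong to $\gtrapprox R^c$ chosen bushes. The total number of chosen bushes is at most $H^2n_j/G$.

Fix one of these lines. Keep a constant fraction of its bushes, so that their intervals $J$ are pairwise nonadjacent and their directions lie in one of four fixed arcs of length $\pi/4$. Divide this arc repeatedly into $H$ equal parts, until the length is at most $w/L$. This takes $O(N)$ steps.

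If every arc has at most five occupied parts, then $O_N(1)$ final arcs are occupied. So three bushes have directions in the same final arc, and we put $\phi=w/L$. Otherwise there are three bushes whose directions lie in pairwise nonadjacent parts of one arc, and we let $\phi>w/L$ be the length of this arc. We select these three bushes.

Pigeonhole $\phi$, the positions of the three intervals in $[0,1]$, and, in the second case, the positions of the three parts in their arc. This costs a factor $\preceq1$.

For each arc, let $A$ be a $\phi L\times L$ rectangle in its direction, and tile $\R^4$ by translates of $A\times A$. By \eqref{drift}, a bush with direction in the arc meets $\lessapprox1$ tiles. So for some time interval, arc and tile, we obtain a set of $\cN\ge1$ lines whose selected bushes number $\preceq\cN/G$. By \eqref{KT}, $\cN\lessapprox d\phi L^2$.

Rotate so that the long side of $A$ is parallel to the $x_2$-axis. A selected bush has a time $t_0$ and a slope $\lambda=O(\phi)$. By \eqref{drift}, the difference $x(t)$ of two of its lines satisfies
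\begin{equation}\label{bush}
\sup_{0\le t\le1}|x_1-\lambda x_2|\lessapprox w,\qquad|(x_1-\lambda x_2)(t_0)|\lessapprox\alpha,\qquad|x_2(t_0)|\lessapprox\beta .
\end{equation}

\subsection{The case $\phi\beta\le\alpha$}
This includes the case $\phi=w/L$. Here $|x_1(t_0)|\lessapprox\alpha$. If two lines share two bushes at times $1/H$ apart, then $|x_1|\preceq\alpha$ and $|x_2|\preceq\beta$ on $[0,1]$. By \eqref{KT}, two such bushes share $\preceq d\alpha\beta$ lines. So $\cN\preceq(\cN/G)^2d\alpha\beta$, and
\[
G^2\preceq d^2L^2\phi\beta\alpha\le(dL\alpha)^2 .
\]
This is \eqref{goal}.

\subsection{The case $\phi\beta>\alpha$}
Now $\beta=L/\La$. Divide $x_1$ by $\phi L$ and $x_2$ by $L$. Then \eqref{bush} holds with slopes $O(1)$, and with $w,\alpha,\beta$ replaced by
\[
w'=w/(\phi L),\qquad\alpha'=w'\La^{-1/2},\qquad\beta'=1/\La .
\]
Put $\delta_1=\max(w',\beta')$, $\delta_2=\min(w',\beta')\ge\alpha'$, and $d'=d\phi L^2$. By \eqref{KT}, a ball of radius $\delta\ge\alpha'$ in $\R^4$ contains $\lessapprox d'\delta^2$ lines.

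The selected bushes form three families. Take one bush from each, with times $t_a$ and slopes $\lambda_a$, $a=1,2,3$. The times are $\gtrsim1/H$ apart, and so are the slopes. The polynomial $(t-t_2)(\lambda-\lambda_3)$ vanishes at the points $(t_a,\lambda_a)$ with $a=2,3$, and has size $\gtrsim H^{-2}$ at the point with $a=1$. Permuting the indices, we see that the three vectors $(1,t_a)\otimes(1,\lambda_a)\in\R^4$ have wedge product $\succeq1$.

Thus \eqref{bush} has the following consequences in the space $\R^4$ of lines.
\begin{enumerate}
\item[(i)] A bush lies in a tube of radius $\lessapprox\delta_1$ with direction $(-t_a,1)\otimes(\lambda_a,1)$. Three such directions, one from each family, have wedge product $\succeq1$.
\item[(ii)] The intersection of two bushes from different families has diameter $\preceq\delta_2$.
\item[(iii)] The intersection of three bushes, one from each family, lies within $\preceq\alpha'$ of a segment of length $\preceq\delta_2$. So it contains $\preceq d'\delta_2\alpha'$ lines.
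\end{enumerate}
In (ii), the two slopes give the bound $w'$ and the two times give the bound $\beta'$. In (iii) we use the three linear forms $(x_1-\lambda_ax_2)(t_a)$.

Choose one of the $\cN$ lines uniformly at random. Let $B_1,B_2,B_3$ be its selected bushes. Let $q_1,q_2$ be the lattice cubes of sides $\delta_1,\delta_2$ that contain it. In the following entropy inequalities we ignore errors $O(\log H)+o(\log R)$.

For a cube $q$ of side $\delta_1$, let $g_a(q)$ be the probability that $B_a$ meets $q$. By (i) and the trilinear Kakeya inequality in $\R^4$ (see \cite{BCT}, and \cite[Theorem 1]{CV} for the dependence on transversality),
\[
\sum_q\big(g_1g_2g_3\big)(q)^{1/2}\preceq1 .
\]
By Jensen's inequality, $2\bH(q_1)\le-\sum_a\mathbb E\log g_a(q_1)$. The mutual information of $B_a$ and $q_1$ is at least $-\mathbb E\log g_a(q_1)$. Hence
\begin{equation}\label{e1}
\sum_a\bH(B_a)\ge\sum_a\bH(B_a,q_1)-\bH(q_1).
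\end{equation}
By submodularity, $\bH(B_a,q_1)+\bH(B_b,q_1)\ge\bH(B_a,B_b)+\bH(q_1)$. Summing over the three pairs,
\begin{equation}\label{e2}
\sum_a\bH(B_a,q_1)\ge\frac12\sum_{a<b}\bH(B_a,B_b)+\frac32\bH(q_1).
\end{equation}
By (ii), any two of the bushes determine $q_2$ up to $\preceq1$ choices. So Shearer's inequality, conditioned on $q_2$, gives
\begin{equation}\label{e3}
\sum_{a<b}\bH(B_a,B_b)\ge2\bH(B_1,B_2,B_3)+\bH(q_2).
\end{equation}
Combining \eqref{e1}--\eqref{e3},
\[
\sum_a\bH(B_a)\ge\tfrac12\bH(q_1)+\tfrac12\bH(q_2)+\bH(B_1,B_2,B_3).
\]

We bound the left side by the number of bushes. On the right we use (iii) and the bound for the number of lines in a ball. This yields
\[
\frac{\cN}{d'\delta_1\delta_2}\cdot\frac{\cN}{d'\delta_2\alpha'}\preceq\Big(\frac\cN G\Big)^3 .
\]
We have $\cN\lessapprox d'$ and $\delta_1\delta_2^2\le w'^2\beta'=\alpha'^2$. Therefore $G\preceq d'\alpha'=dL\alpha$. This is \eqref{goal}, and Proposition \ref{three} is proved.\qed

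\section{Proofs of the main results}\label{sec-final}

\subsection{Two bounds for the density}

\begin{lemma}\label{density}
Let $f^*(A)=\sup_\xi\int_{\xi+A}|f|$. Then
\[
D_r(f)\lesssim r^{-1}\sup_{d(\tau)=r^{-1/2}}\|f_\tau\|_2^2,\qquad
D_r(f)\lesssim\sup_{F:\,r^{-1/2}\le w\le L\le1}f^*(F)\,f^*((rF)^\circ).
\]
\end{lemma}

\begin{proof}
A box has $O(rLw)$ frequencies, so the first bound follows from \eqref{frame}.

For the second, majorize $\mathbf 1_{y+rF}$ by a nonnegative Schwartz function with integral $O(r^2Lw)$ and Fourier support in $(rF)^\circ$. Fix the frequency, expand $|c_b|^2$, and apply Poisson summation in $z_b$. Only $O(1)$ points of the dual lattice contribute, so
\[
\sum_{z_b\in y+rF}|c_b|^2\lesssim rLw\,\|f\chi_b\|_1\,f^*((rF)^\circ).
\]
Now sum over the frequencies.
\end{proof}

Below, $\varphi_\delta=\delta^{-2}\varphi(\cdot/\delta)$, where $\varphi\in C_c^\infty(B^2(0,1))$ has integral $1$.

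\subsection{Proof of \eqref{product}}
Let $3<p_0\le10/3$, and suppose that
\begin{equation}\label{morrey}
d(\tau)^{p_0-4}\|f_\tau\|_2^{p_0-2}\le1\quad\text{for all }\tau .
\end{equation}
Then $\|f\|_2\lesssim1$ and $\|Ef\|_\infty\lesssim1$. Theorem \ref{inverse} and Lemma \ref{density} give
\begin{equation}\label{loc}
\|Ef\|^{p_0}_{L^{p_0}(B_R)}\lesssim_\e R^\e\|f\|_2^2 .
\end{equation}

We remove the factor $R^\e$ by Tao's method. Let $A\lesssim1$ and $X=\{|Ef|>A\}$. By the Stein--Tomas theorem, $X$ meets at most $n=CA^{-4}$ lattice unit cubes. By \cite[Lemma 3.3]{T99}, for any integer $J\ge1$ the set $X$ is covered by $O(Jn^{1/J})$ families of at most $n$ balls. The balls of a family have a common radius $R\lesssim n^{C^J}$, and their centers $(x_k,t_k)$ are $(Rn)^{100}$-separated.

Fix a family. Let $\delta=(Rn)^{-2}$ and
\[
T_kf=(e^{i(x_k\cdot\xi+t_k|\xi|^2)}f)*\varphi_\delta .
\]
On $B_R$ we have $ET_kf=Ef(\cdot+(x_k,t_k))+O(R\delta)$, and the error is less than $A/2$. The function $T_kf$ satisfies \eqref{morrey} up to a constant. For $k\ne k'$, stationary phase gives
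\[
\|T_kT_{k'}^*\|\lesssim\delta^{-20}(Rn)^{-100}\le1/n,
\]
where we include in $T_k$ a fixed smooth cutoff equal to $1$ on the unit disc. So $\sum_k\|T_kf\|_2^2\lesssim\|f\|_2^2$.

Apply \eqref{loc} to each $T_kf$, and sum over the balls and the families. We get
\[
A^{p_0}|X|\lesssim_{J,\e}n^{1/J+\e C^J}\|f\|_2^2 .
\]
Choose $J$ large and then $\e$ small, and sum over dyadic $A$. This shows that $\|Ef\|_p^p\lesssim\|f\|_2^2$ for every $p>p_0$.

Given $p$ and $a$ as in \eqref{product}, normalize the supremum there to be $1$. Then \eqref{morrey} holds for $p_0<p$ close to $p$, and \eqref{product} follows.

\subsection{Proof of Theorem \ref{main}}
As noted in the introduction, we may assume $p\le10/3$. We may also assume that $\e$ is small and that the sum in \eqref{main-est} equals $1$. Put
\[
h(\tau)=d(\tau)^{p-4-\e/2}\|f_\tau\|_2^{p-2}.
\]
Then $\sum_\tau d(\tau)^{-\e/2}h(\tau)\|f_\tau\|_2^2=1$. In particular $\|f\|_2\lesssim1$, and $\sum_{\tau\ni\xi}h(\tau)<\infty$ for almost every $\xi$ with $f(\xi)\ne0$.

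For such $\xi$, let $\tau(\xi)$ be the largest square that maximizes $h$ among the squares containing $\xi$. Let $f_{j,k}$ be the part of $f$ where $d(\tau(\xi))=2^{-j}$ and $h(\tau(\xi))\sim2^{-k}$. Here $j\ge0$ and $k\ge-C(j+1)$.

Any square $\tau$ on which $f_{j,k}$ does not vanish has $h(\tau)\lesssim2^{-k}$. So \eqref{product} gives
\[
\|Ef_{j,k}\|_p^p\lesssim2^{-k}\|f_{j,k}\|_2^2\lesssim\min(2^{-k},2^{-j\e/2}).
\]
The $p$-th roots are summable over $(j,k)$. This proves \eqref{main-est}.

For the failure at $\e=0$ we use the Besicovitch construction, as in \cite{BCSS}. Let $\delta$ be small and dyadic. Let $\tau_k=[k\delta,(k+1)\delta)\times[0,\delta)$ for $0\le k<1/(2\delta)$, and put
\[
f=\sum_k\pm e^{-iz_k\xi_1}\mathbf 1_{\tau_k}.
\]
With $\e=0$, the squares of side $d\ge\delta$ contribute $O(\delta^{p/2}d^{3p/2-5})$ to the sum in \eqref{main-est}. Those of side $d\le\delta$ contribute $O(\delta d^{2p-6})$. For $3<p<10/3$ the total is $O(\delta^{2p-5})$.

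The extension of the $k$-th term has size $\gtrsim\delta^2$ on a tube of dimensions $\sim\delta^{-1}\times\delta^{-1}\times\delta^{-2}$. The axes of these tubes lie in the plane $x_2=0$ and have equally spaced slopes. Their volumes add up to $\sim\delta^{-5}$, and we can choose the $z_k$ so that their union has volume $o(\delta^{-5})$. By the inequalities of Khintchine and H\"older, some choice of signs gives $\|Ef\|_p^p/\delta^{2p-5}\to\infty$.\qed

\subsection{Proofs of Theorem \ref{fractal} and Corollary \ref{smallcap}}
Let $\delta=R^{-1-\e}$, and let $\varphi$ have sufficiently many vanishing moments. By Taylor expansion, every complex measure $\omega$ on the unit disc satisfies
\[
|E(\omega*\varphi_\delta)-E\omega|\lesssim R^{-10}\|\omega\|\quad\text{on }B_R .
\]

Let $p=6s/(3s-2)$, so that $p\le10/3$. Suppose $|g|\le\mathbf 1_Y$, and put $f=(g\,d\mu)*\varphi_\delta$. Then $\|f\|_2^2\lesssim\delta^{s-2}\mu(Y)$, and $f^*(B(0,r))\lesssim r^s$ for all $r$. Covering $F$ and $(rF)^\circ$ by discs in Lemma \ref{density} gives
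\[
D_r(f)\lesssim\sup_F\ \frac Lw w^s\cdot\frac Lw(rL)^{-s}\le r^{1-3s/2}=r^{-2/(p-2)}.
\]
By Theorem \ref{inverse}, $\|E(g\,d\mu)\|^p_{L^p(B_R)}\lesssim R^{2-s+O(\e)}\mu(Y)$.

For general $g$ with $\|g\|_{L^p(\mu)}=1$, apply this to the $O(\log R)$ dyadic level sets with $R^{-C}\le|g|\le R^C$. The rest of $g$ has $L^1(\mu)$ norm $O(R^{-10})$. This proves \eqref{fractal-est}. Larger $p$ follow by interpolation with $L^\infty$.

For the corollary, let $f=\sum a_\xi\varphi_\delta(\cdot-\xi)$, so that $\|f\|_2^2\lesssim\delta^{-2}\#\Xi$. For $r\le R$, Lemma \ref{density} gives
\[
D_r(f)\lesssim\sup_F R^{2\alpha}Lw\Big(1+\frac{R^\alpha}{rL}\Big)\Big(1+\frac{R^\alpha}{rw}\Big)\lesssim R^{2\alpha}(1+R^{2\alpha}r^{-2}).
\]
Hence $rD_r(f)^{1/(2\alpha)}\lesssim R^2$. Theorem \ref{inverse} with $p=2+1/\alpha\le10/3$ gives the claim.

It remains to show that Theorem \ref{fractal} is sharp. The measure with density $cR^{2-s}$ on a disc of radius $c/R$ shows that the power of $R$ cannot be lowered.

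For the exponent $p$, let $\psi\ge0$ be a bump function on $(0,1/2)$. Let $g=1$ and $d\mu=f\,d\xi$, where
\[
f(\xi)=cR^{2-s}\,\psi(R^{1/2}\xi_2)\sum_{0\le k<R^{s/2}/4}\psi\big(R(\xi_1-kR^{-s/2})\big).
\]
In the four ranges of $r$ separated by $R^{-1}$, $R^{-s/2}$ and $R^{-1/2}$, a disc of radius $r$ has measure at most
\[
R^{2-s}r^2,\qquad R^{1-s}r,\qquad R^{1-s/2}r^2,\qquad R^{(1-s)/2}r,
\]
respectively. Each of these is at most $r^s$ in its range. Also
\[
\|f\|_2^2\sim R^{2-s}\|\mu\|\sim R^{(5-3s)/2}.
\]

For $|t|\le R$, the $\xi_1$- and $\xi_2$-derivatives of $e^{it|\xi|^2}f$ have $L^2$ norms $O(R\|f\|_2)$ and $O(R^{1/2}\|f\|_2)$. By Plancherel, half of the $L^2$ mass of $Ef(\cdot,t)$ lies in the rectangle $|x_1|\lesssim R$, $|x_2|\lesssim R^{1/2}$. For $p\ge2$, H\"older's inequality gives
\[
\|Ef\|^p_{L^p(B_{CR})}\gtrsim R\|f\|_2^2\big(R^{-3/2}\|f\|_2^2\big)^{\frac{p-2}2}\sim R^{2-s}\|\mu\|\,R^{1-\frac{(3s-2)(p-2)}4}.
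\]
This contradicts \eqref{fractal-est} for $2\le p<6s/(3s-2)$. By interpolation with $L^\infty$, the estimate also fails for $p<2$.\qed

\end{document}
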